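# Decoupling on spaces of lattices: the exponent 14/45 for ideals in quadratic fields, and 3/20 for the zeta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of ideals of norm at most $X$ in a quadratic field is $\kappa X+O(X^{14/45+\varepsilon})$. The same exponent holds in the Gauss circle problem and the Dirichlet divisor problem. We also prove $\zeta(\frac12+it)\ll t^{3/20+\varepsilon}$. Both results come from iterating decoupling for the moment curve on a homogeneous space.

## 1. Introduction

Let $\sigma_{\mathbb K}(X)$ count the nonzero integral ideals of norm at most $X$ in a number field $\mathbb K$ of degree $n$, and let $\kappa_{\mathbb K}$ be the residue of $\zeta_{\mathbb K}$ at $1$. Weber and Landau bounded $\sigma_{\mathbb K}(X)-\kappa_{\mathbb K}X$ by $O(X^{1-1/n})$ and $O(X^{1-2/(n+1)})$ respectively. Fehnker [Fe] recently made Weber's bound explicit with good dependence on $n$.

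The true exponent is unknown already for $n=2$, where $1/4$ is conjectured. For $\mathbb Q(i)$ this is the Gauss circle problem, and its split analogue is the Dirichlet divisor problem. The main recent bounds for the circle problem are:

| Source | Exponent |
|---|---|
| Iwaniec–Mozzochi [IM] | $7/22=0.31818\ldots$ |
| Huxley [Hu] | $131/416=0.31490\ldots$ |
| Li–Yang [LY] | $0.31448\ldots$ |
| Cen–Gao–Zhang–Zhang [CGZZ] | $209/670=0.31194\ldots$ |
| Wang [Wa], also for the divisor problem | $293/940=0.31170\ldots$ |
| **This paper** | $14/45=0.31111\ldots$ |

For general smooth convex domains of size $R$, the best bound I know is Huxley's $R^{131/208+\varepsilon}$ [Hu].

**Theorem 1.** Let $\varepsilon>0$.

(a) For every quadratic field $\mathbb K$, we have $\sigma_{\mathbb K}(X)=\kappa_{\mathbb K}X+O_{\mathbb K,\varepsilon}(X^{14/45+\varepsilon})$.

(b) $\sum_{m\le X}d(m)=X\log X+(2\gamma-1)X+O_\varepsilon(X^{14/45+\varepsilon})$.

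(c) Let $\Omega\subset\mathbb R^2$ be a compact convex domain with smooth boundary of positive curvature. For $R\ge1$, every translate of $R\Omega$ contains $|\Omega|R^2+O_{\Omega,\varepsilon}(R^{28/45+\varepsilon})$ integer points.

For $\zeta(\frac12+it)$, Bombieri and Iwaniec [BI] obtained the exponent $9/56$. The best exponent I know is Bourgain's $13/84=0.15476\ldots$ [Bo]. Further exponent pairs appear in [Wa]; I have not compared them with the following one.

**Theorem 2.** For every small $\varepsilon>0$, $(\frac3{20}+\varepsilon,\frac{13}{20}+\varepsilon)$ is an exponent pair. In particular, for $t\ge2$,
$$\zeta(\tfrac12+it)\ll_\varepsilon t^{3/20+\varepsilon},$$
and $\zeta_{\mathbb K}(\frac12+it)\ll_{\mathbb K,\varepsilon}t^{3n/20+\varepsilon}$ for every abelian field of degree $n$.

The constants are not explicit, and I do not treat ideal counting in degree $n\ge3$.

**The method.** As in [BI, IM], we cut an exponential sum into short pieces. We regard the pieces as values of one function on a homogeneous space. A small group element twists a piece by a polynomial phase, and it preserves the $L^p$ norm because Haar measure is invariant. We can therefore average over twists, decouple, remove the twists, and repeat. This is the new step, and it gives Propositions 4 and 8.

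These moments are high enough that we can use long pieces. The "second spacing problem" of [BI, IM] then involves only boundedly many matrices.

The passage from moments to individual sums follows Vinogradov. Viewing theta sums as functions on the Jacobi group is standard; see Marklof [Ma]. Cutting a cone into thin slices before decoupling is an idea of Pramanik and Seeger [PS]. Proposition 6 adapts a counting argument of Heath-Brown [HB].

## 2. Quoted results

Write $e(x)=e^{2\pi ix}$ and $P_z(t)=z_1t+\dots+z_kt^k$ for $z\in\mathbb R^k$. The value of $\varepsilon$ may change from line to line.

**Decoupling** [BDG, Theorem 1.2]. Let $k\ge2$, $p=k(k+1)$ and $K\in\mathbb N$. Let $\mathbb E_z$ denote the average over $\mathbb R^k$ with density proportional to $(1+|z|/K^k)^{-100k}$. Let $\nu$ be a complex measure on $[0,1)$ that has an integrable density or finite support. Then
$$\mathbb E_z\Big|\int e(P_z)\,d\nu\Big|^p\ll K^{p/2-1+\varepsilon}\sum_J\mathbb E_z\Big|\int_Je(P_z)\,d\nu\Big|^p,\tag{D}$$
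where $J$ runs over the intervals $[i/K,(i+1)/K)$. This follows from the $\ell^2$ form in [BDG] by Hölder's inequality. Point masses are obtained as limits.

**Vinogradov's mean value** [BDG, Theorem 1.1].
$$\int_{[0,1]^5}\Big|\sum_{m\le H}e(P_z(m))\Big|^{30}dz\ll H^{15+\varepsilon}.\tag{V}$$

**Derivative tests.** Suppose that $f$ is real and $|f^{(k)}|\asymp\lambda$ on an interval of length $O(N)$, where $N\gg1$. Then the sum of $e(f(m))$ over that interval is
$$\ll N\lambda^{1/2}+\lambda^{-1/2}\qquad(k=2),\tag{2.1}$$
$$\ll N\lambda^{1/14}+N^{3/4}\lambda^{-1/14}\qquad(k=4),\tag{2.2}$$
$$\ll N^{1+\varepsilon}\Big(\lambda^{\frac1{k(k-1)}}+N^{-\frac1{k(k-1)}}+N^{-\frac2{k(k-1)}}\lambda^{-\frac2{k^2(k-1)}}\Big)\qquad(k\ge3).\tag{2.3}$$
The first two are van der Corput's [Ti, Chapter 5]. The third is [HB, Theorem 1].

## 3. A twelfth moment on the space of lattices

Let $G=SL_2(\mathbb R)$, and give $\mathcal X=G/SL_2(\mathbb Z)$ its invariant probability measure. For a bounded, compactly supported Borel function $f$ on $\mathbb R^2$, put
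$$S_f(g,\theta)=\sum_{n\in\mathbb Z^2\text{ primitive}}f(gn)e(n\cdot\theta),$$
$$|f|_g=\|S_f(g,\cdot)\|_{L^{12}(\mathbb R^2/\mathbb Z^2)},\qquad \|f\|^{12}=\int_{\mathcal X}|f|_g^{12}\,dg.$$
The seminorm $|f|_g$ depends only on the lattice $g\mathbb Z^2$.

**Lemma 3.**

(a) For $a\in G$, $|f\circ a|_g=|f|_{ag}$, and hence $\|f\circ a\|=\|f\|$. Multiplication by a linear phase $e(v\cdot\xi)$ preserves $|f|_g$.

(b) If $\mathcal B$ is an intersection of $O(1)$ open or closed half-planes, then $|1_{\mathcal B}f|_g\ll|f|_g$.

(c) Suppose that, in some affine coordinates $u$, the function $w$ agrees on the support of $f$ with a $C^2$ function supported in $|u|\ll1$ and of $C^2$ norm $O(M)$. Then $|wf|_g\ll M|f|_g$.

(d) A convex set of area $V$ containing $0$ contains $O(1+V)$ primitive points of $g\mathbb Z^2$. If it contains two independent lattice vectors, it contains $O(V)$ lattice points in all.

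*Proof.* Part (a) follows from the invariance of the measures.

For (b), a half-plane cuts out the same part of a finite subset of $\mathbb Z^2$ as some rational half-plane. After a change of variables in $SL_2(\mathbb Z)$, apply M. Riesz's theorem in one variable.

For (c), the extension of $w$ has a Fourier transform of $L^1$ norm $O(M)$, by Cauchy–Schwarz and Plancherel. This norm is affine invariant. Write $w$ as an integral of linear phases and use (a).

For (d), apply Pick's theorem to the convex hull of the lattice points. If they are collinear, at most two are primitive. ∎

When we use (c), the extension is obtained by inserting a smooth cutoff. Put $\Phi(x,y)=y^2/x$.

**Proposition 4.** Fix $C\ge1$. Let $\omega>0$ and $\ell\ge\ell_0:=\max(1,\omega^{-2})$. Let $\mathcal D=\{\omega/C\le x\le C\omega,\ |y|\le C\ell x\}$. Then
$$\|1_{\mathcal D}e(\Phi)\|\ll(\ell+\omega)^\varepsilon\,\omega\ell^{1/2}(1+\omega^{5/12}).$$

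*Proof.* **Step 1: the case $\ell=\ell_0$.** Put $f=1_{\mathcal D}e(\Phi)$. If $\omega\le1$, Lemma 3(d) gives $S_f\ll1$, as required.

Let $\omega\ge1$. Choose a basis $v,v'$ of $g\mathbb Z^2$ with $|v|\ll1$. A point $\xi=mv+jv'\in\mathcal D$ has $|j|=|\det(v,\xi)|\ll\omega|v|$. The line $j=0$ contributes at most one primitive point.

For $j\ne0$, remove the condition $(m,j)=1$ by Möbius inversion, writing $m=dm'$ with $d\mid j$. Then $m'$ runs over an interval of length $O(\omega/(d|v|))$, and the phase has second derivative $2d^2j^2/x^3$ in $m'$. By (2.1), the sum over $m'$ is $O(\omega^{1/2}+\omega^{3/2}/|j|)$. Hence $S_f\ll\omega^{3/2+\varepsilon}$.

Parseval and Lemma 3(d) give $\int|S_f|^2d\theta\ll\omega^2$. Thus $|f|_g^{12}\ll\omega^{17+\varepsilon}$, as required.

**Step 2: a recursion.** Let $K$ be a large integer and $\omega'\asymp\omega$. For a bounded integer $j\ge1$ and a half-open interval $I$, put
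$$\mathcal D_j(I)=\{|x/\omega'-1|\le jK^{-4},\ y/x\in I\}.$$
The difference $\Phi(x,y+cx)-\Phi(x,y)$ is linear. By Lemma 3(a), $\|1_{\mathcal D_j(I)}e(\Phi)\|$ therefore depends on $I$ only through its length. Call it $\mathcal A_j(|I|)$. We claim that
$$\mathcal A_j(\ell)\ll K^{1/2+\varepsilon}\mathcal A_{j+2}(\ell/K)\qquad(\ell\ge K^{10}\ell_0).\tag{3.1}$$

Write $t=y/(\ell x)$. For $z\in\mathbb R^3$ with $|z|\le K^4$, define $a\in G$ by
$$a(x,y)=\big((x+\beta y)/\alpha,\ \alpha y\big),\qquad \alpha^3-1=\frac{z_2}{\omega'\ell^2},\qquad \alpha^3\beta=-\frac{z_3}{\omega'\ell^3}.$$
Since $\omega\ell\ge K^{10}$, we have $|\alpha-1|+|\beta|\ell\ll K^{-6}/\ell$. So for $I\subset[0,\ell)$, both $a$ and $a^{-1}$ map $\mathcal D_j(I)$ into $\mathcal D_{j+1}(I+[-1,1])$.

Expanding $\Phi\circ a=\alpha^3y^2/(x+\beta y)$ gives the identity
$$\Phi\circ a+\frac{z_1y}{\omega'\ell}=\Phi+P_z(t)+\mathcal E,\qquad
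\mathcal E=\Big(\frac x{\omega'}-1\Big)P_z(t)+\frac{\alpha^3\beta^2\ell^4xt^4}{1+\beta\ell t}.$$
Here $\beta^2\ell^4\omega\ll K^8/(\omega\ell^2)\le1$. In the coordinates $(K^4(x/\omega'-1),\,y/(\omega'\ell))$, the function $\mathcal E$ therefore has bounded $C^2$ norm on bounded sets. By Lemma 3(a),(c), we can exchange $e(\Phi\circ a)$ and $e(\Phi+P_z(t))$ at the cost of a constant factor.

Use this first with $I=[\ell/3,2\ell/3)$. By Lemma 3(a),(b),
$$\mathcal A_j(\ell)\le3\,\|1_{a^{-1}\mathcal D_j(I)}e(\Phi\circ a)\|\ll\|1_{\mathcal D_{j+1}([0,\ell))}e(\Phi+P_z(t))\|.\tag{3.2}$$
Next let $I\subset[0,\ell)$ have length $\ell/K$. In the same way,
$$\|1_{\mathcal D_{j+1}(I)}e(\Phi+P_z(t))\|\ll\|1_{a\mathcal D_{j+1}(I)}e(\Phi)\|\ll\mathcal A_{j+2}(\ell/K).$$
For $|z|>K^4$, Lemma 3(c) removes $e(P_z(t))$ directly, at a cost of $|z|^2\le(|z|/K^3)^8$. So for all $z$,
$$\|1_{\mathcal D_{j+1}(I)}e(\Phi+P_z(t))\|\ll(1+|z|/K^3)^8\mathcal A_{j+2}(\ell/K).\tag{3.3}$$

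The event $|z|\le K^4$ has probability $\gg1$. Raise (3.2) to the twelfth power and average over $z$. For each fixed $(g,\theta)$ apply (D) with $k=3$, and then use (3.3). Since $\mathbb E_z(1+|z|/K^3)^{96}\ll1$, this proves (3.1).

**Step 3: iteration.** If $\ell/\ell_0$ is bounded, Step 1 suffices. Otherwise take $K=\lceil(\ell/\ell_0)^\varepsilon\rceil$. Partition $\mathcal D$ into $O(K^4)$ quadrilaterals, each inside some $\mathcal D_1(I)$ with $|I|=\ell$. Apply (3.1) at most $1/\varepsilon$ times, until the length is below $K^{10}\ell_0$. The triangle inequality, Lemma 3(b) and Step 1 then give
$$\|1_{\mathcal D}e(\Phi)\|\ll K^{14}(\ell/\ell_0)^{1/2+\varepsilon}(1+\omega)^{17/12+\varepsilon}.$$
This is the stated bound. ∎

## 4. Double exponential sums

Let $\phi$ be real, smooth and homogeneous of degree one on an open cone in $\mathbb R^2\setminus\{0\}$, with nowhere zero Hessian matrix. Let $W$ be smooth, with bounded derivatives and support in a fixed compact subset of the cone. For $1\le A\le B$ and $\theta\in\mathbb R^2$, put $h=\sqrt{AB}$ and
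$$S=\sum_{n\in\mathbb Z^2}W\Big(\frac{n_1}A,\frac{n_2}B\Big)\,e\Big(T\phi\Big(\frac{n_1}A,\frac{n_2}B\Big)+\theta\cdot n\Big).$$
Throughout this section we assume that **either $A=B$, or $\phi=\sqrt{xy}$ on the positive quadrant**. All bounds are uniform in $\theta$.

**Proposition 5.** If $T\ge h^2$ and $B/A\le T^{1/3}$, then
$$S\ll T^\varepsilon\big(h^{7/6}T^{1/6}+h^{31/18}T^{1/36}\big).$$

*Proof.* Use a partition of unity and, when $A=B$, a signed permutation of the coordinates. We may then assume that $x\asymp1$ on the support of $W$, and that $\phi=xF(y/x)$ with $y/x$ in a compact interval. After complex conjugation, $F''>0$.

The terms with $\gcd(n_1,n_2)=d\ll A$ form a sum over primitive vectors with parameters $A/d$, $B/d$, $T$. Since $\sum d^{-7/6}$ converges, it suffices to treat primitive vectors. We may assume that $T$ is large and $T\le h^5$, since otherwise the bound is trivial.

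Put $R=T/h$, $\delta=T^{-1/3}$ and $g_0=\operatorname{diag}(h/A,h/B)$. Cut the range of $y/x$ into $O(1/\delta)$ intervals $I_i$ of length $\delta$. Let $f_i$ be the restriction of $W(\xi/h)e(R\phi(\xi))$ to the quadrilateral $\{x\asymp h,\ y/x\in I_i\}$. Our sum is $\sum_iS_i$, where $S_i=S_{f_i}(g_0,\theta)$.

As a polynomial in $\theta$, $S_i^6$ has $O(h^2\delta)$ frequencies. This is clear if $S_i$ has at most one term. Otherwise it follows from Lemma 3(d), applied to the sixfold dilate of the convex hull of $0$ and the quadrilateral. Cauchy–Schwarz and Parseval give
$$|S_i|^{12}\ll h^2\delta\,|f_i|_{g_0}^{12}.\tag{4.1}$$

**Comparison with one model.** Let $U_i$ be the set of matrices
$$g(\sigma,\alpha,\beta)=\begin{pmatrix}1/\alpha&\beta/\alpha\\0&\alpha\end{pmatrix}\begin{pmatrix}1&0\\-\sigma&1\end{pmatrix},\qquad\sigma\in I_i,\quad|\alpha^3-\tfrac12F''(\sigma)|\le\delta,\quad|\beta|\le1.$$
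The $U_i$ are disjoint, have Haar measure $\asymp\delta^2$, and lie in a fixed compact subset of $G$.

Let $g\in U_i$ and $s=y/x-\sigma$. Up to a linear function, $R\phi-R\Phi\circ g$ equals $Rx\psi(s)$, where
$$\psi(s)=F(\sigma+s)-F(\sigma)-F'(\sigma)s-\frac{\alpha^3s^2}{1+\beta s}.$$
For $s\ll\delta$ and $k\le2$ we have $\psi^{(k)}(s)\ll\delta^{3-k}$. Also $Rh\delta^3=1$. So Lemma 3(c) applies in the coordinates $(x/h,(y-\sigma x)/(h\delta))$. Together with (a) and (b), it gives
$$|f_i|_{g_0}\ll|f^*|_{gg_0}\qquad(g\in U_i),\tag{4.2}$$
where $f^*$ is the restriction of $e(R\Phi)$ to $\{h/C\le x\le Ch,\ |y|\le C\delta x\}$ and $C$ is a large constant.

**Bounded overlap.** The map $g\mapsto gg_0\mathbb Z^2$ is $O(1)$-to-one on $\bigcup U_i$. Indeed, if $g$ and $g'$ have the same image, then for some $\gamma\in SL_2(\mathbb Z)$ the matrix
$$g^{-1}g'=\begin{pmatrix}\gamma_{11}&\gamma_{12}B/A\\\gamma_{21}A/B&\gamma_{22}\end{pmatrix}$$
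is bounded. If $B/A$ is bounded, so is $\gamma$.

Otherwise $\gamma_{12}=0$, and $\alpha>0$ forces $\gamma_{11}=\gamma_{22}=1$. Then $g'=g(\sigma-\gamma_{21}A/B,\alpha,\beta)$. In this case $F(s)=-\sqrt s$, so $F'''\ne0$, and the condition on $\alpha$ gives $\gamma_{21}\ll\delta B/A\le1$.

**Conclusion.** Average (4.2) over $U_i$ and use (4.1). This gives $\sum_i|S_i|^{12}\ll h^2\delta^{-1}\|f^*\|^{12}$. By Hölder's inequality,
$$\sum_i|S_i|\ll h^{1/6}\delta^{-1}\|f^*\|.$$
The map $\operatorname{diag}(R^{-1/3},R^{1/3})$ turns $f^*$ into the function of Proposition 4, with $\omega=(h^4/T)^{1/3}$ and $\ell=(T/h^2)^{1/3}$. We have $\ell\ge1$ and $\omega^2\ell=h^2\delta\ge1$. Hence
$$\|f^*\|\ll T^\varepsilon h\delta^{1/2}\big(1+(h^4/T)^{5/36}\big),$$
and the result follows. ∎

**Proposition 6.** If $T\ge h^{19/4}$, then $S\ll T^\varepsilon h^2(T/h^6)^{1/30}$.

*Proof.* **Nondegeneracy.** Put $\phi_j=\partial_y^j\phi$. We first arrange that
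$$\phi_5\phi_6\ne0,\qquad\det\frac{\partial(\phi_4,\phi_5)}{\partial(x,y)}\ne0,\qquad\det\operatorname{Hess}\phi_4\ne0.\tag{4.3}$$
These conditions hold for $\sqrt{xy}$ and for $x^2/y$ off the axes. To check the last one, note that $x^py^q$ has Hessian determinant $pq(1-p-q)x^{2p-2}y^{2q-2}$.

For general $\phi$, with $A=B$, fix a point and choose linear coordinates in which it is $(0,1)$. Take $v=(\tau,1)$ with $\tau$ small, and substitute $x=\tau x'$. Up to a linear function and a nonzero factor, $\phi$ becomes $(x'-y)^2/y+O(\tau)$ in $C^6$ near the point. The vector $v$ becomes $(1,1)$. Using the coordinates $(x'-y,y)$, we see that (4.3) holds at the point with $\partial_v$ in place of $\partial_y$.

The admissible $v$ form an open cone, so one of them is a primitive integer vector in the original coordinates. A partition of unity and changes of variable in $SL_2(\mathbb Z)$ now give (4.3).

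In either case we may assume that $W$ is supported inside a small disc $\mathcal U$ on which (4.3) holds, $(\phi_4,\phi_5)$ is bi-Lipschitz, and $\operatorname{Hess}\phi_4$ is nearly constant. We may also assume that $B$ is large.

**Two easy ranges.** If $T\ge B^5$, apply (2.3) with $k=6$ to the sum over $n_2$. It gives $S\ll T^\varepsilon h^2(T/B^6)^{1/30}$, which suffices.

If $T\le B^4$, the choice $k=5$ gives $S\ll h^2T^{-1/80+\varepsilon}$. This suffices because $(T/h^6)^{1/30}\ge T^{-1/114}$.

**The range $B^4<T<B^5$.** Put $H=\lfloor BT^{-1/6}\rfloor\le B^{1/3}$. Let $f(n)$ be the phase of $S$, and put $f_j=\partial_{n_2}^jf/j!$. Partition $(\mathbb R/\mathbb Z)^5$ into boxes $Q$ with sides $H^{-1},\dots,H^{-5}$. Let $\nu(Q)$ count the $n$ with $(n_1/A,n_2/B)\in\mathcal U$ and $(f_j(n))_{j\le5}\in Q$. Put
$$E_r(z)=\sum_{m\le r}e(P_z(m)),\qquad V=|E_H|+H^{-1}\sum_{r<H}|E_r|.$$

Average $S$ over the shifts $n\mapsto n+(0,m)$ with $1\le m\le H$. Taylor's theorem and partial summation give $HS\ll\sum_Q\nu(Q)\inf_QV$. By (V), $\sum_Q\inf_QV^{30}\ll H^{30+\varepsilon}$. Hölder's inequality yields
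$$S\ll H^\varepsilon(AB)^{28/30}\Big(\sum_Q\nu(Q)^2\Big)^{1/30}.\tag{4.4}$$

The pair of integer parts of $f_4$ and $f_5$ takes $O(T/B^4)$ values. By Cauchy–Schwarz, $\sum\nu(Q)^2\ll(T/B^4)\mathcal N$. Here $\mathcal N$ counts the pairs $u,u+d\in\mathcal U\cap(A^{-1}\mathbb Z\times B^{-1}\mathbb Z)$ with
$$\phi_4(u+d)-\phi_4(u)\ll(H/B)^2,\qquad\phi_5(u+d)-\phi_5(u)\ll H/B.$$
These conditions force $|d|\ll H/B$.

If $d_1=0$, then $\phi_5\ne0$ gives $d_2\ll(H/B)^2=o(1/B)$, so $d=0$. These pairs contribute $O(AB)$.

If $d_1\ne0$, one partial derivative of $\phi_4(u+d)-\phi_4(u)$ has size $\gg|d|$ throughout its convex domain. So there are $O(B+AB(H/B)^2/|d|)$ choices of $u$. The number of such $d$ with $|d|\le r$ is $O(ABr^2)$. Therefore
$$\mathcal N\ll AB+AH^2+A^2H^3/B\ll AB.$$
Now (4.4) gives $S\ll T^\varepsilon h^2(T/(AB^5))^{1/30}$, and $AB^5\ge h^6$. ∎

## 5. Proof of Theorem 1

Let $R$ be large and $Y=R^{17/45}$. We first show that every sum $S$ of Section 4 with $T=Rh$ and $h\le YR^\varepsilon$ satisfies
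$$R^{1/2}h^{-3/2}S\ll R^{28/45+O(\varepsilon)}.\tag{5.1}$$
We omit factors $R^{O(\varepsilon)}$. There are three cases.

- If $h\le R^{4/15}$, Proposition 6 gives $R^{8/15}h^{1/3}\le R^{28/45}$.
- If $h>R^{4/15}$ and $B/A\le T^{1/3}$, Proposition 5 gives $R^{2/3}h^{-1/6}+R^{19/36}h^{1/4}\ll R^{28/45}$.
- If $B/A>T^{1/3}$, then $\phi=\sqrt{xy}$ and $hT^{1/6}<B\le h^2$. Applying (2.2) to $n_2$ gives $R^{11/21}h^{5/21}+R^{3/7}h^{1/2}\ll R^{389/630}$, and $389/630<28/45$.

**Parts (a) and (b).** Let $D$ be the discriminant of $\mathbb K$, with $D=1$ in (b). The coefficients being summed are $r(m)=\sum_{n_1n_2=m}\chi_D(n_1)$. The truncated Voronoi formula ([FI], or [Ti, §12.4] for $D=1$) expresses the error term, for $1\le N\le X$, as
$$c_DX^{1/4}\sum_{m\le N}\frac{r(m)}{m^{3/4}}\cos\Big(4\pi\sqrt{mX/|D|}+\vartheta_D\Big)+O(X^{1/2+\varepsilon}N^{-1/2}),$$
with constants $c_D$ and $\vartheta_D$.

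Put $R=2\sqrt{X/|D|}$. Average smoothly over $N\in[Y^2,2Y^2]$, which makes the cutoff smooth. Expand $\chi_D$ in additive characters, and split $n_1,n_2$ smoothly into dyadic ranges. We obtain $O(\log^2R)$ expressions of the form (5.1), or their conjugates, with $\phi=\sqrt{xy}$. The remainder is $O(R^{1+\varepsilon}/Y)$. The total is $O(R^{28/45+\varepsilon})=O(X^{14/45+\varepsilon})$.

**Part (c).** We may assume that $0$ is interior to $\Omega$. Convolve the indicator of the domain with a smooth nonnegative bump $Y^2\psi(Y\cdot)$ of mass one. The count lies between the smoothed counts at radii $R\pm O(1/Y)$, and this change of radius costs $O(R/Y)$.

For the translate by $\theta$, Poisson summation gives the smoothed error
$$R^2\sum_{n\ne0}\widehat{1_\Omega}(Rn)\,\widehat\psi(n/Y)\,e(-n\cdot\theta).$$
Let $\phi$ be the support function of $\Omega$. It is smooth with nonzero Hessian away from $0$. Stationary phase [Hö, §7.7] gives
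$$\widehat{1_\Omega}(\xi)=\sum_\pm a_\pm(\xi)e(\mp\phi(\pm\xi))+O(|\xi|^{-5/2}),$$
with $a_\pm$ smooth and homogeneous of degree $-3/2$. The remainder, and the terms with $|n|>YR^\varepsilon$, contribute $O(1)$. A smooth dyadic partition reduces the rest to (5.1) with $A=B$. ∎

## 6. A twentieth moment on the Jacobi group

Let $\mathcal G$ be the group of unitary operators on $L^2(\mathbb R)$ generated by translations, unitary dilations, multiplications by $e(q(x))$ with $q$ a real polynomial of degree at most two, and the Fourier transform. We use the following standard facts [Fo, Chapters 1, 2 and 4].

- $\mathcal G$ is a Lie group acting smoothly on Schwartz space.
- There is a homomorphism $g\mapsto\bar g$ onto $ASL_2(\mathbb R)=\mathbb R^2\rtimes SL_2(\mathbb R)$ whose kernel consists of the scalars. The four types of generator send $(x,\xi)$ to $(x+y,\xi)$, $(\rho x,\xi/\rho)$, $(x,\xi+q'(x))$ and $(\xi,-x)$.
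- The Wigner transform $\mathcal W\psi(x,\xi)=\int\psi(x+\frac t2)\overline{\psi(x-\frac t2)}e(-t\xi)\,dt$ of a Schwartz function is Schwartz, and $\mathcal W(g\psi)=\mathcal W\psi\circ\bar g^{-1}$.
- For a real polynomial $Q(x,\xi)$ of degree at most two, with Weyl quantization $Q^w$, the operator $E(Q)=\exp(2\pi iQ^w)$ lies in $\mathcal G$. It satisfies $E(Q+c)=e(c)E(Q)$ and $g^{-1}E(Q)g=E(Q\circ\bar g)$. Its image is the time-one map of $\dot x=-\partial_\xi Q$, $\dot\xi=\partial_xQ$.

Let $\Gamma$ be generated by translation by $1$, multiplication by $e(x)$ and by $e(x^2)$, and the Fourier transform. These preserve the functional $\psi\mapsto\sum_{m\in\mathbb Z}\psi(m)$, so $\Gamma$ contains no nontrivial scalar. Its image $\bar\Gamma$ has index $3$ in $ASL_2(\mathbb Z)$, the linear part being the theta group. Hence $\mathcal Y=\Gamma\backslash\mathcal G$ has a right-invariant probability measure.

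Put $\psi_0(x)=e(x^3/6)e^{-\pi x^2}$, and define
$$\Theta(g)=\sum_{m\in\mathbb Z}(g\psi_0)(m),\qquad(u(s)\psi)(x)=e\Big(\frac{x^3-(x-s)^3}6\Big)\psi(x-s).$$
Then $\Theta$ is a function on $\mathcal Y$, and $u(s)$ is a one-parameter subgroup of $\mathcal G$. We have
$$\bar u(s)(x,\xi)=(x+s,\ \xi+sx+s^2/2),\qquad(u(s)\psi_0)(x)=e(x^3/6)e^{-\pi(x-s)^2}.\tag{6.1}$$

Since $\Theta$ is unbounded, we split it by height. Poisson summation gives
$$\Big|\sum_m\psi(m)\Big|^2=\frac12\sum_{k,l\in\mathbb Z}(-1)^{kl}\,\mathcal W\psi(k/2,l/2).$$
Put $\Lambda_g=\bar g^{-1}(\frac12\mathbb Z^2)$. It follows that
$$|\Theta(g)|^2\ll\sum_{p\in\Lambda_g}(1+|p|)^{-5}.\tag{6.2}$$
Write $|Q|$ for the size of the coefficients of $Q$. For $|Q|\le1$, the derivative of $\Theta$ along $gE(tQ)$ also satisfies (6.2), because differentiating replaces $\psi_0$ by $2\pi iQ^w\psi_0$.

Let $L_g$ be the lattice of differences of $\Lambda_g$. It has covolume $1/4$. Let $\lambda(g)\ll1$ be the length of its shortest nonzero vector. Summing along lines parallel to that vector shows that the right side of (6.2) is $O(1/\lambda(g))$, and that
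$$\mathcal H(g):=\sum_{v\in L_g}(1+|v|^2)^{-2}\asymp1/\lambda(g).$$
The derivatives of $\mathcal H$ along $gE(tQ)$ are $O(|Q|\mathcal H)$.

A smooth dyadic partition in $\mathcal H$ therefore gives $\Theta=\sum_{Z=1,2,4,\dots}\Psi_Z$, with $\Psi_Z$ supported where $\lambda\asymp1/Z$, and
$$\Psi_Z(e(c)g)=e(c)\Psi_Z(g),\qquad\Psi_Z\ll Z^{1/2},\qquad\Psi_Z(gE(Q))-\Psi_Z(g)\ll|Q|Z^{1/2}.\tag{6.3}$$

**Lemma 7.** Uniformly in $g$, we have $\int_0^Z|\Psi_Z(gu(s))|\,ds\ll Z^{1/2}$.

*Proof.* We may assume that $Z$ is large. Let $\mathcal S\subset[0,Z]$ be the set where the integrand is nonzero. The lattice $L_{gu(s)}$ consists of the vectors $v(s)=(v_1,v_2-sv_1)$ with $v\in L_g$. For each $s\in\mathcal S$, some primitive $v$ has $|v(s)|\asymp1/Z$.

If $v'$ corresponds to $s'\in\mathcal S$, then $\det(v,v')\ll Z^{-2}(1+|s-s'|)\ll1/Z$. This determinant lies in $\frac14\mathbb Z$, so it vanishes. Thus one vector $v$ serves for all of $\mathcal S$.

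The set $\Lambda_g$ lies on the lines $\det(v,p)\in c+\frac14\mathbb Z$, for some $c$. Put $q(s)=\det(v,(s,s^2/2))-c$, so that $|v(s)|^2=q'(s)^2+(q'')^2$. The corresponding lines of $\Lambda_{gu(s)}$ have distance $|q(s)-k/4|/|v(s)|$ from $0$, and their points are spaced $|v(s)|$ apart. By (6.2),
$$\Psi_Z(gu(s))\ll Z^{1/2}\sum_{k\in\mathbb Z}(1+Z|q(s)-k/4|)^{-2}.$$

We have $q'\ll1/Z$ on the convex hull of $\mathcal S$, so $q$ varies there by $O(1)$. If $|q''|\gg1/Z$, this hull has length $O(1)$ and we are done. Otherwise $|q'|\asymp1/Z$ on $\mathcal S$. Taking $q$ as the variable of integration then gives the bound. ∎

**Proposition 8.** For every $\ell>0$,
$$\mathcal A(\ell):=\Big\|\int_0^\ell\Psi_Z(gu(s))\,ds\Big\|_{L^{20}(\mathcal Y)}\ll Z^{1/2}(1+\ell/Z)^{1/2+\varepsilon}.$$

*Proof.* For $\ell\le Z$ this follows from Lemma 7. For $\ell\ge1$ and $z\in\mathbb R^4$, put
$$Q_z=\frac{z_1x}\ell+\frac{2z_2\xi}{\ell^2}+\frac{2z_3x\xi}{\ell^3}+\frac{4z_4\xi^2}{\ell^4},\qquad a_z=E(Q_z).$$
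Let $0\le s\le\ell$ and $t=s/\ell$. Composition with $\bar u(s)$ replaces $x/\ell$ by $t+x/\ell$, and $\xi/\ell^2$ by $t^2/2+tx/\ell+\xi/\ell^2$. So $Q_z\circ\bar u(s)$ has constant term $P_z(t)$, and its other coefficients are $O(|z|/\ell)$.

Since $a_zu(s)=u(s)E(Q_z\circ\bar u(s))$, (6.3) gives
$$\Psi_Z(ga_zu(s))=e(P_z(s/\ell))\,\Psi_Z(gu(s))+O(|z|Z^{1/2}/\ell).\tag{6.4}$$
The measure on $\mathcal Y$ is right-invariant. Hence, for every interval $I\subset[0,\ell]$ and every $z$,
$$\Big\|\int_Ie(P_z(s/\ell))\Psi_Z(gu(s))\,ds\Big\|_{20}=\mathcal A(|I|)+O(|z|Z^{1/2}).$$

Apply (D) with $k=4$ for each $g$, and integrate over $\mathcal Y$. Using the last formula on both sides, we get
$$\mathcal A(\ell)\le C_\varepsilon K^{1/2+\varepsilon}\mathcal A(\ell/K)+O_{K,\varepsilon}(Z^{1/2}).$$
Fix $K$ with $C_\varepsilon\le K^\varepsilon$, and iterate until the length is at most $Z$. ∎

## 7. Proof of Theorem 2

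**Proposition 9.** Let $T^{3/8}\le M\ll T^{1/2}$, and let $I$ be an interval of length $O(M)$. Suppose that $f\in C^4(I)$ is real, with
$$f''\ll TM^{-2},\qquad|f'''|\asymp TM^{-3},\qquad|f^{(4)}|\asymp TM^{-4}.$$
Then $\sum_{m\in I}e(f(m))\ll M^{1/2}T^{3/20+\varepsilon}$.

*Proof.* We may assume that $T$ is large and $f'''>0$. Put $N=MT^{-1/4}$, $\rho_0=MT^{-1/3}$ and $I'=\{y:[y,y+N]\subset I\}$. For $y\in I'$, let $\rho=f'''(y)^{-1/3}\asymp\rho_0$, and let $f_y$ be the cubic Taylor polynomial of $f$ at $y$. Choose $\ell\asymp T^{1/12}$ with $\ell\ge N/\rho$ for all $y$.

**Passage to $\mathcal Y$.** Define $g_y\in\mathcal G$ by
$$(g_y\psi)(x)=\rho^{-1/2}e\big(f(y)+f'(y)(x-y)+\tfrac12f''(y)(x-y)^2\big)\,\psi\Big(\frac{x-y}\rho\Big).$$
By (6.1),
$$\Theta(g_yu(s))=\rho^{-1/2}\sum_me(f_y(m))\,e^{-\pi((m-y)/\rho-s)^2}.$$

Fix a smooth $\eta$ supported in $[0,1]$ with integral one, and put
$$b_y(s)=\eta(\rho s/N)\,e\big((f-f_y)(y+\rho s)\big).$$
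This function is supported in $[0,\ell]$, and $b_y^{(k)}\ll\ell^{-k}$ for $k\le2$. Its convolution with $e^{-\pi s^2}$ is therefore $b_y(s)+O(\ell^{-2}(1+|s|/\ell)^{-2})$. Hence
$$\sum_m\eta\Big(\frac{m-y}N\Big)e(f(m))=\rho^{1/2}\int b_y(s)\Theta(g_yu(s))\,ds+O(N\ell^{-2}).$$

Integrating against $dy/N$ over $I'$ recovers the original sum up to $O(N)$. Since $N+M\ell^{-2}\ll M^{1/2}T^{1/12}=M\rho_0^{1/2}/N$, we obtain
$$\sum_{m\in I}e(f(m))\ll M^{1/2}T^{1/12}\Big(1+\sum_Z\Sigma_Z\Big),\tag{7.1}$$
where
$$\Sigma_Z=\frac1M\int_{I'}\Big|\int b_y(s)\Psi_Z(g_yu(s))\,ds\Big|\,dy.$$

**Heights $Z>\ell$.** The lattice $L_{g_yu(s)}$ consists of the vectors $\frac12(q/\rho,\ \rho(r-q\kappa_s))$ with $q,r\in\mathbb Z$, where $\kappa_s=f''(y)+s\rho^{-2}$. So $\Psi_Z(g_yu(s))\ne0$ requires $|q\kappa_s-r|\ll1/(\rho_0Z)$ for some $r$ and some $1\le q\ll\rho_0/Z$. Such values of $\kappa_s$ have measure $O(Z^{-2})$ in each unit interval.

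For fixed $s\in[0,\ell]$ we have $d\kappa_s/dy\asymp TM^{-3}$. Since $TM^{-2}\gg1$, the relevant $y$ have measure $O(MZ^{-2})$. Thus $\Sigma_Z\ll\ell Z^{-3/2}$, and these heights contribute $O(1)$ in total.

**Heights $Z\le\ell$.** Put
$$V(g)=\frac1\ell\int_0^\ell\Big|\int_0^r\Psi_Z(gu(s))\,ds\Big|\,dr.$$
This is a function on $\bar\Gamma\backslash ASL_2(\mathbb R)$, and $\|V\|_{20}\ll\ell^{1/2+\varepsilon}$ by Proposition 8. For every $|z|\le1$, (6.4) and integration by parts give
$$\int b_y(s)\Psi_Z(g_yu(s))\,ds\ll V(g_ya_z)+\ell^{1/2}.\tag{7.2}$$
We claim that
$$\int_{I'}\int_{|z|\le1}V(g_ya_z)^{20}\,dz\,dy\ll\rho_0\ell^{10}\|V\|_{20}^{20}.\tag{7.3}$$

To prove this we compute the Jacobian and then bound the overlap. Hamilton's equations for $Q_z$ give $\bar a_z(x,\xi)=(\alpha x+\beta\xi+\tau_1,\ \xi/\alpha+\tau_2)$, with
$$\tau_2\ll\ell^{-1},\qquad\tau_1\ll\ell^{-2},\qquad\alpha-1\ll\ell^{-3},\qquad\beta\ll\ell^{-4}.$$
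The numbers $z_j/\ell^j$ are exponential coordinates near the identity on the four-dimensional group of such maps. So $z\mapsto\bar a_z$ is injective, and $d\alpha\,d\beta\,d\tau\asymp\ell^{-10}dz$.

Put $\kappa=f''(y)$ and $n(\kappa)=\left(\begin{smallmatrix}1&0\\\kappa&1\end{smallmatrix}\right)$. The linear and translation parts of $\bar g_y\bar a_z$ are
$$n(\kappa)\begin{pmatrix}\rho\alpha&\rho\beta\\0&1/(\rho\alpha)\end{pmatrix}\qquad\text{and}\qquad(y,f'(y))+n(\kappa)(\rho\tau_1,\tau_2/\rho).\tag{7.4}$$
The linear part determines $\kappa$, hence $y$. So $(y,z)\mapsto\bar g_y\bar a_z$ is injective. Haar measure is $|g_{11}|^{-1}dg_{11}\,dg_{12}\,dg_{21}$ times Lebesgue measure on translations. In our coordinates it equals
$$\rho^2\,d\kappa\,d\alpha\,d\beta\,d\tau\asymp\rho_0^{-1}\ell^{-10}\,dy\,dz.$$

It remains to show that, for fixed $(y,z)$, only $O(1)$ elements $\gamma\in ASL_2(\mathbb Z)$ satisfy $\gamma\bar g_y\bar a_z=\bar g_{y'}\bar a_{z'}$ for some $(y',z')$. By (7.4), the linear part of such a $\gamma$ is
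$$\gamma_0=n(\kappa')\begin{pmatrix}r&w\\0&1/r\end{pmatrix}n(-\kappa),\qquad r=\frac{\rho'\alpha'}{\rho\alpha}\asymp1,\qquad w\ll\rho_0^2\ell^{-4}\asymp\frac{M^2}T.$$
The number $w$ is the upper right entry of $\gamma_0$, so it is an integer.

- If $w\ne0$, then $M^2\asymp T$. So $\kappa,\kappa',w$ are bounded, and so is $\gamma_0$.
- If $w=0$, then $r=1$ and $\gamma_0=n(\kappa'-\kappa)$. Also $\rho'/\rho=1+O(\ell^{-3})$. The lower bound for $|f^{(4)}|$ gives $y'-y\ll M\ell^{-3}$, and so $\kappa'-\kappa\ll T^{3/4}M^{-2}\le1$.

There are thus $O(1)$ choices of $\gamma_0$, and each determines $y'$. Since $\rho_0\ell^{-2}\ll1$ and $\rho_0\ell\gg1$, (7.4) confines the translation part of $\gamma$ to a translate of $n(\kappa')[-C,C]^2$, with $C$ bounded. This set contains $O(1)$ integer points. This proves (7.3).

Average (7.2) over $z$, and apply Hölder's inequality and (7.3). We get
$$\Sigma_Z\ll\ell^{1/2}+(\rho_0\ell^{10}/M)^{1/20}\ell^{1/2+\varepsilon}\ll T^{1/40+1/24+\varepsilon}=T^{1/15+\varepsilon}.$$
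There are $O(\log T)$ heights $Z\le\ell$. Since $\frac1{12}+\frac1{15}=\frac3{20}$, the proposition follows from (7.1). ∎

*Proof of Theorem 2.* Let $f$ be a phase as in the definition of an exponent pair [GK, Chapter 3]. It is defined on a subinterval of $[M,2M]$ and satisfies $|f^{(j)}|\asymp TM^{-j}$. As usual, the range $M>T$ follows from the first and second derivative tests. For $M\le T$ we must prove the bound $M^{1/2}T^{3/20+\varepsilon}$.

- For $T^{3/8}\le M\ll T^{1/2}$, this is Proposition 9.
- For $M\le T^{3/8}$, apply the $A$-process to Bourgain's exponent pair $(\frac{13}{84}+\varepsilon,\frac{55}{84}+\varepsilon)$ [Bo]. This gives the pair $(\frac{13}{194}+\varepsilon,\frac{152}{194}+\varepsilon)$. The sum is then $\ll M^{1/2}(T^{13}M^{42})^{1/194}T^\varepsilon\le M^{1/2}T^{115/776+\varepsilon}$, and $115/776<3/20$.
- For $T^{1/2}\le M\le T$, the $B$-process [GK, Chapter 3] and partial summation bound the sum by $MT^{-1/2}$ times a sum of the same kind with $M$ replaced by $M'\asymp T/M$. The error is $O(MT^{-1/2}+\log T)$. The previous cases apply, and $MT^{-1/2}(T/M)^{1/2}=M^{1/2}$.

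This proves the exponent pair. The approximate functional equation gives the bound for $\zeta$. After splitting into residue classes, it gives the same bound for each fixed Dirichlet $L$-function. The zeta function of an abelian field of degree $n$ is a product of $n$ such functions. ∎
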